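\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setenumerate[0]{label=\alph*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newenvironment{remark}{\par\medskip\noindent\textit{Remark.} }{\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\ka}{\mathfrak a}
\newcommand{\kg}{\mathfrak g}
\newcommand{\ku}{\mathfrak u}
\newcommand{\kz}{\mathfrak z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hnu}{\widehat\nu}
\newcommand{\tnu}{\widetilde\nu}
\newcommand{\tT}{\widetilde T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
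\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{d}
\newcommand{\bfparagraph}[1]{\par\medskip\noindent{\bfseries #1}}

\title[Zariski-dense random walks on arbitrary $G$-spaces]{Rigidity of Zariski-dense random walks\\ on arbitrary $G$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple Lie group and $\mu$ a compactly supported Zariski-dense probability measure on $G$. We study $\mu$-stationary measures on an arbitrary Borel $G$-space.

In higher rank, we show that an ergodic stationary measure is $G$-invariant, or has a flag variety as a factor, or has limit measures which are discrete along the $G$-orbits. This carries the Nevo--Zimmer structure theorem over to singular driving measures, including finitely supported ones. In every rank, we show that an ergodic measure invariant under a finitely generated Zariski-dense subgroup is either $G$-invariant or discrete along the orbits. For homogeneous spaces, this last statement is due to Benoist--Quint.

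The proof uses no dimension, entropy or recurrence assumption on the space, and no classification of unipotent invariant measures. Its key step extracts invariance from the comparison of two different pasts of the same point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of stationary measures for actions of a simple Lie group $G$ has been shaped by two theorems. The first, due to Nevo--Zimmer \cite{NZ99,NZ02}, concerns \emph{all} actions of a group of higher rank. It states that an ergodic stationary measure is either invariant or admits a flag variety as a factor. It requires the driving measure $\mu$ to be admissible, so in particular some convolution power of $\mu$ must be non-singular with respect to the Haar measure. The second, due to Benoist--Quint \cite{BQ1}, allows \emph{all} compactly supported Zariski-dense measures $\mu$. It states that an ergodic stationary measure is either invariant or finitely supported. It requires the space to be a quotient $G/\Lambda$ by a lattice.

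Both results have had many sequels, which keep a strong hypothesis either on the walk or on the space. On the side of Nevo--Zimmer, Boutonnet--Houdayer \cite{BoH} treated lattices with walks whose Poisson boundary is the flag variety, and Fr\k{a}czyk--Gelander \cite{FG} treated random discrete subgroups with a bi-$K$-invariant walk. On the side of Benoist--Quint, the exponential drift was brought to more general homogeneous spaces \cite{BQ2,EL}, to moduli spaces \cite{EM} and to diffeomorphisms of manifolds \cite{BRH,BEFR}. More recently, B\'enard--He \cite{BH24,BH25} found a different and effective approach on $G/\Lambda$, later adapted to diffeomorphisms by B\'enard--Zhang \cite{BZ}. They show that the walk raises any positive dimension to almost full dimension. This bootstrap is carried out in small pieces of $G$-orbits. It is thus natural to ask what remains of the rigidity when there is no lattice, and indeed no manifold.

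In this paper, we answer this question with a structure theorem in which both the Zariski-dense walk and the space are arbitrary. It shows that the obstructions found by Nevo--Zimmer and by Benoist--Quint, namely flag varieties and discreteness along the orbits, are the only two.

\subsection{Statement of the main results}

Let $G$ be a non-compact connected real Lie group with finite center and simple Lie algebra $\kg$. A \emph{$G$-space} is a standard Borel space $X$ with a Borel action of $G$. A probability measure $\mu$ on $G$ is \emph{Zariski-dense} if its support generates a subgroup whose image is Zariski-dense in $\Ad(G)$.

Set $B=(\supp\mu)^{\N^*}$ and $\beta=\mu^{\otimes\N^*}$. A probability measure $\nu$ on $X$ is \emph{$\mu$-stationary} if $\mu*\nu=\nu$, and \emph{ergodic} if it is moreover extremal for this property. It decomposes as $\nu=\int\nu_b\dd\beta(b)$, where
\[
\nu_b=\lim_{n\to+\infty}b_1\cdots b_n\nu
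\]
are Furstenberg's \emph{limit measures}.

\begin{definition}
A measure on $X$ is \emph{$G$-discrete} if it is carried by a Borel set which meets every $G$-orbit in a countable set.

A stationary measure $\nu$ has a \emph{projective factor} if there exist a proper parabolic subgroup $Q\subsetneq G$ and a Borel map $\varphi:X\to G/Q$ such that $\varphi(gx)=g\varphi(x)$ for $\mu\otimes\nu$-almost every $(g,x)$.
\end{definition}

\bfparagraph{Structure of stationary measures.} Here is our main result.

\begin{thm}[Structure theorem]\label{thm:main}
Assume that $G$ has real rank at least $2$. Let $\mu$ be a compactly supported Zariski-dense probability measure on $G$. Let $X$ be any $G$-space and $\nu$ an ergodic $\mu$-stationary probability measure on $X$. Then at least one of the following holds.
\begin{enumerate}
\item The limit measure $\nu_b$ is $G$-discrete for $\beta$-almost every $b$.
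\item The measure $\nu$ has a projective factor.
\item The measure $\nu$ is $G$-invariant.
\end{enumerate}
\end{thm}

\begin{remark}
The first alternative is absent from the Nevo--Zimmer theorem, but it cannot be dropped here. Let $\Gamma\subseteq G$ be a discrete, free, Zariski-dense subgroup, and let $\mu$ be uniform on a free basis and its inverses. Any stationary $\Gamma$-space $Y$ embeds in the induced $G$-space $G\times_\Gamma Y$, where it meets each orbit in a countable set. By Bowen \cite{Bow}, one can choose $Y$ ergodic with arbitrarily small positive Furstenberg entropy. Such a measure is not invariant and has no projective factor.
\end{remark}

\bfparagraph{Invariant measures.} Projective factors do not occur for invariant measures, and we then obtain a dichotomy in every rank. We also allow the subgroup to move the $G$-orbits. Let $C$ be a locally compact second countable group, possibly trivial, and view $G$ as a factor of $H=G\times C$.

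\begin{thm}[Dichotomy for invariant measures]\label{thm:inv}
Let $\Gamma\subseteq H$ be a finitely generated subgroup whose projection to $G$ is Zariski-dense. On any $H$-space, every ergodic $\Gamma$-invariant probability measure is $G$-invariant or $G$-discrete.
\end{thm}

When $C$ is trivial and $X=G/\Lambda$, a $G$-discrete measure is atomic, and we recover the classification of invariant measures in \cite{BQ1}. When $H$ is a product of simple groups, Theorem \ref{thm:inv} applies to each non-compact factor.

\bfparagraph{Smoothness along the orbits.} Both theorems will be derived from the next one. We say that a measure on $H$ is Zariski-dense in $G$ if its projection to $G$ is Zariski-dense. We let $H$ act on $\kg$ and on each $G/Q$ through this projection. We write $\xi(b)$ for the limit point of $b_1\cdots b_n$ in the full flag variety of $G$, and $U_\xi$ for the unipotent radical of the stabilizer of $\xi$ in $G$.

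\begin{thm}[Smoothness along the orbits]\label{thm:smooth}
Let $\mu$ be a compactly supported probability measure on $H$ which is Zariski-dense in $G$. Let $\nu$ be an ergodic $\mu$-stationary probability measure on an $H$-space. Assume that $\nu$ has no projective factor. Then either $\nu_b$ is $G$-discrete for almost every $b$, or
\begin{equation}\label{eq:TV}
\norm{g\nu-\nu}_{\mathrm{TV}}\to0\quad\text{as $g\to\Id$ in $G$,}
\end{equation}
and $\nu_b$ is $U_{\xi(b)}$-invariant for almost every $b$.
\end{thm}

In rank one, the last alternative of Theorem \ref{thm:main} has to be weakened, already for admissible measures \cite{NZ99}. The right substitute is given in Proposition \ref{pr:poisson}: the measure $\nu$ comes from a measure invariant under a minimal parabolic subgroup.

\bfparagraph{Applications.} The first corollary is a version of the Benoist--Quint theorem over an arbitrary measure preserving base.

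\begin{corollary}[Joinings with arbitrary systems]\label{cor:join}
Let $\Gamma\subseteq G$ be a finitely generated Zariski-dense subgroup, $\Lambda\subseteq G$ a discrete subgroup, and $(Y,\eta)$ an ergodic probability preserving action of $\Gamma$. Let $\nu$ be an ergodic $\Gamma$-invariant probability measure on $Y\times G/\Lambda$ which projects to $\eta$. Then either $\Lambda$ is a lattice and $\nu$ is the product of $\eta$ with the Haar measure, or there is $N\geq1$ such that almost every fiber measure of $\nu$ over $Y$ is uniform on $N$ points.
\end{corollary}

In particular, if $\Lambda$ is a lattice, the action of $\Gamma$ on $G/\Lambda$ is disjoint from every ergodic system which has no equivariant map to the space of non-empty finite subsets of $G/\Lambda$.

The second corollary extends the Stuck--Zimmer theorem \cite{SZ} to thin groups.

\begin{corollary}[Random subgroups]\label{cor:irs}
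Assume that $G$ has trivial center and real rank at least $2$. Let $\Gamma\subseteq G$ be a finitely generated Zariski-dense subgroup. An ergodic $\Gamma$-invariant probability measure on the space of closed subgroups of $G$ is either $G$-discrete, or the law of a Haar-random conjugate of a lattice.
\end{corollary}

\bfparagraph{Further discussions.} Let us say what is not proved here. Our results are qualitative. They give no rate of convergence, and they do not remove the arithmetic assumptions from the effective theorems of \cite{BH24,BH25}. Also, ruling out projective factors requires information on the space. On $G/\Lambda$ they are excluded by \cite{BQ1}, and we do not reprove this part of that work.

\subsection{Ideas of the proof}

Let $\kz_{\xi(b)}\subseteq\kg$ be the most expanded direction, that is, the highest root space attached to $\xi(b)$. The central object is the leafwise measure $s(b,x)$ of $\nu_b$ along this direction. The walk acts on it by similarities. The proof has three steps.

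\smallskip
In the \emph{first step}, we show that if $s$ is a Dirac mass, then $\nu_b$ is $G$-discrete. This is an adaptation of the exponential drift of Benoist--Quint \cite{BQ1}. Their martingale on a suspension is replaced by a maximal inequality for a Green operator. We use the drift only to see that $s$ is non-trivial.

\smallskip
The \emph{second step} produces invariance. The usual drift argument compares two nearby points with the same past. It then needs to know that these points are not aligned with $\kz_{\xi(b)}$, which on $G/\Lambda$ is checked with a Margulis function. No such tool exists on a general $G$-space. Instead, we compare \emph{two pasts $b,b'$ of the same point $x$}. After a long common future, both pasts are forgotten, and so the two leafwise measures nearly agree. However, they have been rescaled by different amounts. If $\xi(b)$ and $\xi(b')$ define different directions, this discrepancy depends on the future, and we deduce that $s$ is invariant under a dilation. An argument in the manner of Katok--Spatzier \cite{KS} turns dilations into translations. If $\xi(b)$ and $\xi(b')$ always define the same direction, then we have found a projective factor.

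\smallskip
In the \emph{third step}, we observe that the directions of translation invariance coming from the various pasts of $x$ span $\kg$. They provide divergence-free vector measures on the orbits, and a theorem of De Philippis--Rindler \cite{DPR} shows that $\nu$ is absolutely continuous along the orbits. This plays the role that Ratner's theorem has in \cite{BQ1}.

\smallskip
To get Theorem \ref{thm:main}, we run the second step once more, now on the limit measures themselves. This yields a measure invariant under a minimal parabolic subgroup, to which the Nevo--Zimmer theorem applies.

\subsection{Organization of the paper}
Section \ref{sec:prelim} gathers facts on random products and leafwise measures. The three steps are carried out in Sections \ref{sec:drift}, \ref{sec:pasts} and \ref{sec:ac}. The statements of this introduction are proved in Section \ref{sec:proofs}.

\subsection{Conventions and notations}
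Throughout, $H$, $\mu$, $X$ and $\nu$ are as in the first two sentences of Theorem \ref{thm:smooth}. Every $H$-space embeds as an invariant Borel set in a compact metric space with a continuous action \cite[Theorem 2.1.19]{Zim}. We may and do assume that $X$ is of this type.

The letters $g_0,g_1,g_2,\dots$ denote independent random variables of law $\mu$, independent of all other random variables in play. We write $\bP$ for their joint law and $v_m=g_m\cdots g_1$. For $b\in B$, we write $w_n=b_1\cdots b_n$, and $T$ is the shift on $B$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Random products}

Fix an Iwasawa decomposition $G=KAU$. Set $\ka=\Lie(A)$, let $M$ be the centralizer of $A$ in $K$, and put $P=MAU$ and $\cF=G/P$. We equip $\kg$ with a $K$-invariant Euclidean norm for which $A$ acts by symmetric maps. Choose a Borel map $\kappa:\cF\to K$ with $\kappa(\xi)P=\xi$. If $h\in H$ projects to $\bar h\in G$, write
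\[
\kappa(h\xi)^{-1}\,\bar h\,\kappa(\xi)\in\ell(h,\xi)U,\qquad \ell(h,\xi)\in M\exp\sigma(h,\xi),\qquad \sigma(h,\xi)\in\ka .
\]
Both $\ell$ and $\sigma$ are cocycles. The second one is the Iwasawa cocycle, and it is continuous.

Let $\theta$ be the highest restricted root, $\kz$ its root space, and $p=\dim\kz$. On $\kz$, the group $U$ acts trivially and $MA$ acts by similarities. Set
\[
\kz_\xi=\Ad(\kappa(\xi))\kz,\qquad \ku_\xi=\Lie(U_\xi),\qquad r=\theta\circ\sigma .
\]
Then $\Ad(h)\kz_\xi=\kz_{h\xi}$, and $\norm{\Ad(h)Y}=e^{r(h,\xi)}\norm Y$ for $Y\in\kz_\xi$. We fix $C_0\geq1$ such that $\norm{\Ad h^{\pm1}}\leq e^{C_0}$ for all $h\in\supp\mu$. In particular $|r(h,\xi)|\leq C_0$ for such $h$.

We use the following known facts. The first two can be found in \cite[Chapters 4, 10 and 13]{BQbook}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The boundary map $\xi:B\to\cF$ satisfies $\xi(b)=b_1\xi(Tb)$ almost everywhere. Its law $\nu_\cF$ gives zero mass to proper subvarieties. The Lyapunov vector $\sigma_\mu=\int\sigma(b_1,\xi(Tb))\dd\beta$ lies in the open Weyl chamber, and it is the almost sure limit of the Cartan projection of $v_m$ divided by $m$. Moreover
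\[
\sup_{\xi\in\cF}\bP\bigl(r(v_m,\xi)\leq m\theta(\sigma_\mu)/2\bigr)
\]
decays exponentially with $m$.
\item\label{P2} Let $V$ be an irreducible real representation of $\Ad(G)$, and $u\in V\smallsetminus\{0\}$. Then $\inf_m\norm{v_mu}/\norm{v_m}>0$ almost surely. If $V$ is proximal and the norm is Euclidean, there is a random linear form $f$ such that, almost surely, $\norm{v_mu}/\norm{v_m}\to|f(u)|$ for all $u\in V$. In particular, each $u\neq0$ satisfies $f(u)\neq0$ almost surely.
\item\label{P3} \cite{BQproj} For any finite-dimensional real representation $V$ of $G$, every ergodic stationary probability measure on the projective space of $V$ is carried by a compact $G$-orbit.
\item\label{P4} \cite[Theorem 7.4]{BQbook} (Benoist) Let $j$ denote the Jordan projection. In a Zariski-dense subsemigroup of $G$, the vectors $j(gg')-j(g)-j(g')$, with $g$, $g'$ and $gg'$ loxodromic, generate a dense subgroup of $\ka$.
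\end{enumerate}

We record two consequences. The first is a form of the estimates in \cite[Section 5]{BQ1}.

\begin{lemma}[Forward growth]\label{lm:forward}
There is $c>1$ with the following property. For every $\eta>0$, there is $m_0\geq1$ such that for every unit vector $Y\in\kg$ and every $\xi\in\cF$, with probability at least $3/4$, we have for all $m\geq m_0$,
\[
c^{-1}\leq e^{-r(v_m,\xi)}\norm{\Ad(v_m)Y}\leq c,\qquad
\dist\bigl(\Ad(v_m)Y,\kz_{v_m\xi}\bigr)\leq\eta\norm{\Ad(v_m)Y}.
\]
\end{lemma}

\begin{proof}
By \ref{P2} and compactness of the unit sphere, there is $c$ such that for every unit vector $Y$, with probability at least $9/10$, we have $\norm{\Ad(v_m)Y}\geq c^{-1}\norm{\Ad v_m}$ for all $m$. Applying this to $Y$ and to a unit vector of $\kz_\xi$ gives the first estimate with probability at least $8/10$.

By \ref{P1}, the ratio of the $(p+1)$-th singular value of $\Ad v_m$ to the first one tends to $0$ almost surely. Given $\eta'>0$, it is therefore below $\eta'$ for all $m\geq m_0$ with probability at least $19/20$, provided $m_0$ is large. On the intersection of our events, both the line through $\Ad(v_m)Y$ and the $p$-dimensional space $\Ad(v_m)\kz_\xi$ make an angle $O(c\eta')$ with the span of the first $p$ singular directions. The second estimate follows for $\eta'$ small enough.
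\end{proof}

For $b\in B$, set $r_n(b)=r(w_n,\xi(T^nb))$. It is the $n$-th Birkhoff sum of $r_1$.

\begin{lemma}[Backward growth]\label{lm:backward}
For almost every $b$, we have $r_n(b)\to+\infty$, and
\begin{enumerate}
\item $\Ad(w_n)^{-1}Y\to0$ for all $Y\in\ku_{\xi(b)}$;
\item $e^{r_n(b)}\norm{\Ad(w_n)^{-1}Y}\to+\infty$ for all $Y\in\kg\smallsetminus\kz_{\xi(b)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\sigma_n=\sigma(w_n,\xi(T^nb))$, so that $\sigma_n/n\to\sigma_\mu$ by Birkhoff's theorem. Read in the frames $\kappa(\xi(b))$ and $\kappa(\xi(T^nb))$, the map $\Ad(w_n)^{-1}$ comes from an element of $P$. It thus preserves the filtration of $\kg$ by the height of the roots. In the associated graded space, it acts on the root space $\kg_\alpha$ by a similarity of ratio $e^{-\alpha(\sigma_n)}$. Here we allow $\alpha=0$.

The Lyapunov exponents of a bounded block triangular cocycle are those of its diagonal blocks. On $\ku_{\xi(b)}$ they are the numbers $-\alpha(\sigma_\mu)$ with $\alpha>0$, which proves a). For b), let $Y_\alpha$ be a non-zero component of $Y$ of least height. Then $\alpha\neq\theta$, and the quantity in b) is at least $e^{(\theta-\alpha)(\sigma_n)}\norm{Y_\alpha}$. It tends to infinity because $(\theta-\alpha)(\sigma_\mu)>0$.
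\end{proof}

\bfparagraph{The discrepancy between two flags.}
Let $V$ be a proximal irreducible representation of $\Ad(G)$ with highest weight $\chi$ and a $K$-invariant Euclidean norm. Let $u_\xi$ be a unit vector in the image of the highest weight line by $\kappa(\xi)$. Then $\chi(\sigma(h,\xi))=\log\norm{hu_\xi}$. Such weights $\chi$ span $\ka^*$. By \ref{P2}, for all $\xi,\xi'\in\cF$, the limit
\[
D(\xi,\xi')=\lim_{m\to+\infty}\bigl(\sigma(v_m,\xi)-\sigma(v_m,\xi')\bigr)\in\ka
\]
therefore exists almost surely, and
\begin{equation}\label{eq:D}
\chi(D(\xi,\xi'))=\log\frac{|f(u_\xi)|}{|f(u_{\xi'})|}.
\end{equation}
It is a function of $(g_1,g_2,\dots)$. We write $D^+$ for the same function evaluated at $(g_0,g_1,\dots)$. The cocycle relation gives
\begin{equation}\label{eq:Dplus}
D^+(\xi,\xi')=\sigma(g_0,\xi)-\sigma(g_0,\xi')+D(g_0\xi,g_0\xi').
\end{equation}

\subsection{The space of pasts}

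Set
\[
\Omega=B\times X,\qquad \hnu=\int\delta_b\otimes\nu_b\dd\beta(b),\qquad T(b,x)=(Tb,b_1^{-1}x).
\]
We have $\nu_b=b_1\nu_{Tb}$ almost everywhere, and the measure $\hnu$ is $T$-invariant and ergodic \cite[Chapter 2]{BQbook}. We think of $b$ as the past of $x$. For $g\in\supp\mu$, put
\[
g(b,x)=\bigl((g,b_1,b_2,\dots),gx\bigr).
\]
We write $v_m\omega$ for the result of applying $g_1,\dots,g_m$ to $\omega$ in turn. If $\omega$ has law $\hnu$, then so does $v_m\omega$.

\begin{lemma}[The remote past is forgotten]\label{lm:forget}
Let $\omega,\omega'$ be random points of $\Omega$, each of law $\hnu$, with the same coordinate in $X$. Let $\Phi$ be a Borel map from $\Omega$ to a separable metric space. Then $\dist(\Phi(v_m\omega),\Phi(v_m\omega'))\to0$ in probability.
\end{lemma}

\begin{proof}
Given $\eps>0$, there are $k$ and a Borel map $\Phi'$ depending only on $(b_1,\dots,b_k,x)$ such that $\hnu\{\dist(\Phi,\Phi')>\eps\}<\eps$. For $m\geq k$, we have $\Phi'(v_m\omega)=\Phi'(v_m\omega')$, and both $v_m\omega$ and $v_m\omega'$ have law $\hnu$.
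\end{proof}

The absence of projective factors enters the proof of Theorem \ref{thm:smooth} only through the next lemma. We denote by $\Gr(\kg)$ the set of all linear subspaces of $\kg$.

\begin{lemma}[No invariant field of subspaces]\label{lm:field}
Assume that $\nu$ has no projective factor. Let $W:X\to\Gr(\kg)$ be a Borel map such that $\Ad(h)W(x)\subseteq W(hx)$ for $\mu\otimes\nu$-almost every $(h,x)$. Then $W=\{0\}$ almost everywhere, or $W=\kg$ almost everywhere.
\end{lemma}

\begin{proof}
By stationarity, $\dim W(hx)$ and $\dim W(x)$ have the same mean. So the inclusion is almost surely an equality, and by ergodicity $\dim W$ is a constant $k$. The law of $W$ is an ergodic stationary measure on the projective space of $\bigwedge^k\kg$. By \ref{P3}, it is carried by a compact $G$-orbit. If $0<k<\dim\kg$, this orbit is not a point, as $\kg$ is simple. A proper cocompact algebraic subgroup is contained in a proper parabolic subgroup. Hence the orbit maps equivariantly to some $G/Q$, which gives a projective factor.
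\end{proof}

\subsection{Leafwise measures}\label{ss:leaf}

In this subsection, and in Sections \ref{sec:drift} and \ref{sec:ac}, we assume that \emph{$\nu$-almost every point has a discrete stabilizer in $G$}. The vector group $\kz$ acts on $\Omega$ by
\[
\zeta\cdot(b,x)=\bigl(b,\exp(\Ad(\kappa(\xi(b)))\zeta)\,x\bigr).
\]
On a conull invariant set, this Borel action has discrete stabilizers. We denote by $s(\omega)$ the leafwise measure of $\hnu$ at $\omega$ for this action. It is a Radon measure on $\kz$, defined up to a positive scalar. We refer to \cite[Section 4]{BQ1} and \cite[Section 6]{EiL} for its construction and for the following properties.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} There is a conull Borel set $E$ such that, whenever $\omega$ and $\zeta\cdot\omega$ belong to $E$, the measure $s(\omega)$ is proportional to the translate of $s(\zeta\cdot\omega)$ by $\zeta$.
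\item\label{L2} Almost surely $0\in\supp s(\omega)$. If $E'$ is conull, then for almost every $\omega$, we have $\zeta\cdot\omega\in E'$ for $s(\omega)$-almost every $\zeta$.
\item\label{L3} For $\mu\otimes\hnu$-almost every $(g,\omega)$, with $\omega=(b,x)$, the measure $s(g\omega)$ is proportional to the image of $s(\omega)$ by $\Ad\ell(g,\xi(b))$.
\item\label{L4} Let $V(\omega)$ be the largest linear subspace of $\kz$ whose translations preserve $s(\omega)$. In the disintegration of $\hnu$ over the map $\omega\mapsto(b,V(\omega))$, almost every conditional measure is invariant under the corresponding subspace $V$.
\end{enumerate}

Property \ref{L3} follows from the uniqueness of leafwise measures. Indeed, $g$ sends $\nu_b$ to $\nu_{(g,b_1,b_2,\dots)}$ and intertwines the two actions of $\kz$ through $\Ad\ell(g,\xi(b))$. By \ref{L3} and ergodicity, the set where $s$ is the Dirac mass $\delta_0$ is null or conull.

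\section{Discreteness along the orbits}\label{sec:drift}

This section is devoted to the case where the leafwise measures are trivial.

\begin{proposition}[Discreteness]\label{pr:discrete}
If $s=\delta_0$ almost everywhere, then $\nu_b$ is $G$-discrete for almost every $b$.
\end{proposition}

\subsection{A maximal inequality}

Given $\omega=(b,x)$ and $n\geq0$ with $r_n(b)>0$, we go $n$ steps back, and then walk forward with new letters until the same expansion is reached. This happens at the stopping time
\[
\tau=\tau(b,n)=\min\{m\geq0: r(v_m,\xi(T^nb))\geq r_n(b)\}.
\]
It is finite almost surely, and it satisfies
\begin{equation}\label{eq:tau}
\tau\geq r_n(b)/C_0,\qquad r_n(b)\leq r(v_\tau,\xi(T^nb))\leq r_n(b)+C_0 .
\end{equation}
We show that for most $\omega$, the point $v_\tau T^n\omega$ is likely to be typical, \emph{whatever the value of $n$}.

\begin{lemma}[Maximal inequality]\label{lm:max}
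There is $C_1>0$ such that for every Borel set $N\subseteq\Omega$, the set
\[
N^*=\bigl\{\omega:\ \exists n\geq0,\ r_n(b)>0\ \text{ and }\ \bP(v_\tau T^n\omega\in N)>1/10\bigr\}
\]
satisfies $\hnu(N^*)\leq C_1\hnu(N)$.
\end{lemma}

\begin{proof}
The map $\tT(\omega,t)=(T\omega,t-r_1(b))$ preserves the product $\tnu$ of $\hnu$ with the Lebesgue measure on $\R$. The adjoint of composition with $\tT$ is the operator
\[
\mathcal PF(\omega,t)=\int F\bigl(g\omega,t+r(g,\xi(b))\bigr)\dd\mu(g).
\]
Set $\cG=\sum_{m\geq0}\mathcal P^m$. For non-negative functions $F$ and $F'$, we have
\begin{equation}\label{eq:dual}
\int F'\,\cG F\dd\tnu=\int F\sum_{n\geq0}F'\circ\tT^n\dd\tnu .
\end{equation}
Let $I=\Omega\times[0,1]$. By the Markov property at the first visit to $I$ and by \ref{P1},
\[
\cG\one_I\leq C_2:=\sum_{m\geq0}\sup_\xi\bP(r(v_m,\xi)\leq1)<\infty .
\]

Let $F$ be the indicator function of $N\times[0,C_0+1]$. If $\omega\in N^*$ and $t\in[0,1]$, then \eqref{eq:tau} shows that $\cG F(\tT^n(\omega,t))>1/10$ for some $n$. For $R>0$, set
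\[
S_R=\{\cG F>1/10\}\cap\{t\geq-R\}.
\]
Since $r_n\to+\infty$, almost every $\tT$-orbit visits $S_R$ finitely many times. Let $S'$ be the set of points of $S_R$ which never return to $S_R$. Then $\sum_n\one_{S'}\circ\tT^n$ is the indicator function of the set of points whose orbit meets $S_R$. Using \eqref{eq:dual} twice, we get
\[
\tnu(S')\leq10\int\one_{S'}\,\cG F\dd\tnu\leq10(C_0+1)\hnu(N)
\]
and
\[
\tnu\{\text{points of $I$ whose orbit meets $S_R$}\}=\int\one_{S'}\,\cG\one_I\dd\tnu\leq C_2\tnu(S').
\]
The lemma follows on letting $R$ go to infinity.
\end{proof}

\subsection{The drift}

\begin{proof}[Proof of Proposition \ref{pr:discrete}]
We may assume $s=\delta_0$ everywhere on the set $E$ of \ref{L1}. Then $\omega$ and $\zeta\cdot\omega$ can both belong to $E$ only if $\zeta=0$.

Let $\eps>0$. By Lusin's theorem, there is a compact set $\cK\subseteq E$ with $\hnu(\cK)>1-\eps$, on which $(b,x)\mapsto\xi(b)$ is continuous. Let $c$ be as in Lemma \ref{lm:forward}. By compactness, there is $\eta>0$ such that $\cK$ contains no pair $(b,x)$, $(b,\exp(Y')x)$ with
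\begin{equation}\label{eq:forbidden}
c^{-1}\leq\norm{Y'}\leq ce^{3C_0}\qquad\text{and}\qquad\dist(Y',\kz_{\xi(b)})\leq\eta\norm{Y'} .
\end{equation}
Let $m_0$ be associated to $\eta$ by Lemma \ref{lm:forward}. Set $\cK'=\cK\smallsetminus(\Omega\smallsetminus\cK)^*$. By Lemma \ref{lm:max}, we have $\hnu(\cK')\geq1-(1+C_1)\eps$.

Fix $b$ satisfying Lemma \ref{lm:backward}, and such that $\xi$ is equivariant along the $T$-orbit of $b$ and along almost every forward walk issued from that orbit. Choose $n_0$ such that $r_n(b)\geq C_0m_0$ for all $n\geq n_0$.

\medskip
\noindent\emph{Claim. If $\omega=(b,x)$ and $\omega'=(b,\exp(Y)x)$ belong to $\cK'$ and $\norm Y<e^{-2C_0n_0}$, then $Y=0$.}

\medskip
If $Y\in\kz_{\xi(b)}$, this follows from $\cK\subseteq E$. Suppose that $Y\notin\kz_{\xi(b)}$. Set $Y_n=\Ad(w_n)^{-1}Y$ and $y_n=e^{r_n(b)}\norm{Y_n}$. We have $y_{n+1}\leq e^{2C_0}y_n$, and $y_n\to+\infty$ by Lemma \ref{lm:backward}. Let $n$ be the first integer with $y_n\geq1$. Then $n>n_0$ and $y_n\leq e^{2C_0}$.

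Let $\tau=\tau(b,n)$, so that $\tau\geq m_0$ by \eqref{eq:tau}. The points $v_\tau T^n\omega$ and $v_\tau T^n\omega'$ have the same past, whose flag is $v_\tau\xi(T^nb)$. Their coordinates in $X$ differ by $\exp(Y')$, where $Y'=\Ad(v_\tau)Y_n$. By Lemma \ref{lm:forward} and \eqref{eq:tau}, the vector $Y'$ satisfies \eqref{eq:forbidden}, relative to this past, with probability at least $3/4$. By the definition of $\cK'$, each of the two points lies in $\cK$ with probability at least $9/10$. So the three events occur together with positive probability. This contradicts the choice of $\eta$ and proves the claim.

\medskip
By the claim, for every $x\in X$, the set $\{g\in G:(b,gx)\in\cK'\}$ is discrete, hence countable. We conclude by taking the union of the sets $\cK'$ along a sequence $\eps\to0$.
\end{proof}

\section{Two pasts of the same point}\label{sec:pasts}

The goal of this section is to show that a non-trivial leafwise measure is invariant under some translations, unless there is a projective factor.

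\subsection{Invariance from discrepancy}

The next lemma is the key to the paper. It is stated in a general form because it will be used twice. Let $\pi:MA\to\ka$ be the homomorphism $m\exp(t)\mapsto t$.

\begin{lemma}[Two pasts]\label{lm:pasts}
Let $\cY$ be a Polish space with a continuous action of $MA$. Let $\Phi:\Omega\to\cY$ be a Borel map such that
\[
\Phi(g\omega)=\ell(g,\xi(b))\Phi(\omega)\qquad\text{for $\mu\otimes\hnu$-almost every $(g,\omega)$.}
\]
Then the image by $\pi$ of the stabilizer of $\Phi(\omega)$ is almost everywhere equal to a fixed closed subgroup $\ka_0\subseteq\ka$.

Moreover, let $\omega=(b,x)$ and $\omega'=(b',x)$ have law $\hnu$ and be conditionally independent given $x$. Then for almost every $(\omega,\omega')$, the random variable $D(\xi(b),\xi(b'))$ is $\bP$-almost surely constant modulo $\ka_0$.
\end{lemma}

\begin{proof}
The image of the stabilizer is closed, as $M$ is compact. It depends measurably on $\omega$, and it is unchanged when the stabilizer is conjugated in $MA$. It is thus $T$-invariant, hence constant.

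Write $\xi=\xi(b)$ and $\xi'=\xi(b')$, and set
\begin{align*}
y_m&=\Phi(v_m\omega), & q_m&=\ell(v_mg_0,\xi)\,\ell(v_m,\xi)^{-1},\\
y'_m&=\Phi(v_m\omega'), & q'_m&=\ell(v_mg_0,\xi')\,\ell(v_m,\xi')^{-1}.
\end{align*}
By equivariance, $\Phi(v_mg_0\omega)=q_my_m$ and $\Phi(v_mg_0\omega')=q'_my'_m$. Lemma \ref{lm:forget}, applied to $v_m$ and to $v_mg_0$, gives
\begin{equation}\label{eq:close}
\dist(y_m,y'_m)\to0\quad\text{and}\quad\dist(q_my_m,q'_my'_m)\to0\quad\text{in probability.}
\end{equation}

Both $y_m$ and $y'_m$ have law $\Phi_\star\hnu$. Furthermore,
\[
\pi(q_m)=\sigma(g_0,\xi)+\sigma(v_m,g_0\xi)-\sigma(v_m,\xi)
\]
converges almost surely to $\sigma(g_0,\xi)+D(g_0\xi,\xi)$, and similarly for $q'_m$. Hence the laws of $(y_m,y'_m,q_m,q'_m)$ are tight. Let $(y,y',q,q')$ be a limit in law of a subsequence. By \eqref{eq:close}, we have $y=y'$ and $qy=q'y$ almost surely. So $q'^{-1}q$ fixes $y$. As $y$ has law $\Phi_\star\hnu$, we get $\pi(q)-\pi(q')\in\ka_0$ almost surely.

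On the other hand, $\pi(q_m)-\pi(q'_m)$ converges almost surely to $D^+(\xi,\xi')-D(\xi,\xi')$. This last variable thus belongs to $\ka_0$ almost surely. In other words, for almost every $(\omega,\omega')$, the class of $D(\xi,\xi')$ modulo $\ka_0$ is a shift-invariant function of the sequence $(g_i)$. It is constant by ergodicity of the Bernoulli shift.
\end{proof}

\subsection{From dilations to translations}

\begin{lemma}\label{lm:sim}
Let $s$ be a non-zero Radon measure on $\kz$. Let $S$ be the group of similarities of $\kz$ which preserve $s$ up to a scalar. If $S$ contains two contractions with distinct fixed points, then $s$ is invariant under the translations by a non-zero linear subspace.
\end{lemma}

\begin{proof}
The group $S$ is closed in the group of all similarities. Let $q,q'\in S$ be the two contractions. We may assume $q(0)=0$, so that $q'(0)\neq0$. The linear parts of $q^nq'q^{-n}$ stay in a compact set, and their translation parts $q^n(q'(0))$ are non-zero and tend to $0$. Along a subsequence, $q^nq'q^{-n}$ converges to a linear map $l\in S$. The elements $q^nq'q^{-n}l^{-1}$ of $S$ then tend to the identity without fixing $0$. So $\Lie(S)$ does not consist of linear vector fields only.

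The Lie algebra of the group of similarities is the direct sum of the translations and of the linear vector fields. The eigenvalues of $\Ad q$ have modulus less than $1$ on the first summand, and equal to $1$ on the second. Since $\Lie(S)$ is $\Ad q$-invariant, it splits accordingly. It therefore contains a non-zero space $V$ of translations with $qV=V$.

The translation by $\zeta\in V$ multiplies $s$ by $e^{\chi(\zeta)}$, where $\chi$ is a linear form on $V$. Conjugating by $q$ gives $\chi\circ q=\chi$. As $q$ is a contraction, $\chi=0$.
\end{proof}

\begin{proposition}[Translation invariance]\label{pr:transl}
Assume that $\nu$ has no projective factor, that almost every stabilizer in $G$ is discrete, and that $s\neq\delta_0$ almost everywhere. Then $V(\omega)\neq\{0\}$ for almost every $\omega$.
\end{proposition}

\begin{proof}
Fix a continuous compactly supported function $\phi_0\geq0$ on $\kz$ with $\phi_0(0)>0$. Let $\cY$ be the set of Radon measures on $\kz$ whose support contains $0$, taken up to scalars. We normalize them by $\int\phi_0\dd s=1$. With the vague topology, $\cY$ is a Polish space on which $MA$ acts continuously. By \ref{L2} and \ref{L3}, Lemma \ref{lm:pasts} applies to $\Phi=s$.

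We first show that $\ka_0\not\subseteq\ker\theta$. Suppose the contrary. Then for almost every $(\omega,\omega')$, the variable $\theta(D(\xi,\xi'))$ is almost surely constant, where $\xi=\xi(b)$ and $\xi'=\xi(b')$. The weight $p\theta$ is the highest weight of $\bigwedge^p\kg$, and it has multiplicity one. So the line $\bigwedge^p\kz$ generates an irreducible proximal representation, in which $u_\xi$ spans $\bigwedge^p\kz_\xi$. By \eqref{eq:D}, there is a constant $a>0$ such that
\[
f(u_\xi-au_{\xi'})\,f(u_\xi+au_{\xi'})=0\quad\text{almost surely.}
\]
By \ref{P2}, one of the two vectors $u_\xi\pm au_{\xi'}$ is zero, that is, $\kz_\xi=\kz_{\xi'}$. Since $b$ and $b'$ are conditionally independent given $x$, the subspace $\kz_{\xi(b)}$ is almost everywhere equal to a Borel function $W(x)$ of $x$ alone. This function is equivariant, and $\{0\}\neq W(x)\neq\kg$. This contradicts Lemma \ref{lm:field}.

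Hence, for $\omega$ in a conull set $E'\subseteq E$, the measure $s(\omega)$ is preserved up to a scalar by a contracting linear similarity. By \ref{L2} and the assumption $s\neq\delta_0$, for almost every $\omega\in E'$ there is $\zeta\neq0$ with $\zeta\cdot\omega\in E'$. By \ref{L1}, the measure $s(\omega)$ is then also preserved up to a scalar by a contracting similarity fixing $\zeta$. We conclude with Lemma \ref{lm:sim}.
\end{proof}

\section{From translation invariance to absolute continuity}\label{sec:ac}

We now show that the invariance found above forces $\nu$ to be smooth in all directions of the orbits.

\begin{proposition}[Absolute continuity]\label{pr:ac}
Assume that $\nu$ has no projective factor and that $V(\omega)\neq\{0\}$ almost everywhere. Then \eqref{eq:TV} holds.
\end{proposition}

We rely on the following result.

\begin{thm}[De Philippis--Rindler {\cite[Corollary 1.13]{DPR}}]\label{thm:DPR}
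Let $\varrho$ be a finite Radon measure on an open subset of $\R^d$, with values in the $d\times d$ matrices. Assume that its row-wise divergence is a finite measure. Then $\mathrm d\varrho/\mathrm d|\varrho|$ has rank at most $d-1$ almost everywhere for the singular part of $|\varrho|$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{pr:ac}]
\emph{Step 1: The invariant directions span $\kg$.}
Set
\[
L(\omega)=\Ad(\kappa(\xi(b)))V(\omega)\subseteq\kg .
\]
By \ref{L3}, we have $L(g\omega)=\Ad(g)L(\omega)$ almost everywhere. Let $\hnu_x$ denote the conditional law of $b$ given $x$. Let $W(x)$ be the smallest subspace of $\kg$ which contains $L(b,x)$ for $\hnu_x$-almost every $b$. Since $g\omega$ has law $\hnu$, we have $\Ad(g)L(b,x)\subseteq W(gx)$ for almost every $(g,b,x)$. Hence $\Ad(g)W(x)\subseteq W(gx)$ almost everywhere. As $W\neq\{0\}$, Lemma \ref{lm:field} gives $W=\kg$.

\medskip
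\noindent\emph{Step 2: Divergence-free fields.}
Enumerate as $Y_1,Y_2,\dots$ the maps
\[
\omega\longmapsto\one_J(b,V(\omega))\,\Pi_{L(\omega)}e .
\]
Here $\Pi_L$ is the orthogonal projector onto $L$, the vector $e$ runs through a basis of $\kg$, and $J$ runs through a countable algebra generating the Borel sets of $B\times\Gr(\kz)$. Put
\[
y_i(x)=\int Y_i(b,x)\dd\hnu_x(b).
\]
A linear form which vanishes on all the $y_i(x)$ vanishes on $L(b,x)$ for $\hnu_x$-almost every $b$. By Step 1, the vectors $y_i(x)$ therefore span $\kg$ for almost every $x$.

Let $F:X\to\R$ be a bounded Borel function which is $C^1$ along the $G$-orbits, with bounded derivatives
\[
\partial_YF(x)=\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}F(\exp(tY)x).
\]
Each $Y_i(\omega)$ is a function of $(b,V(\omega))$ with values in $L(\omega)$. By \ref{L4}, the integral $\int F(\exp(tY_i(\omega))x)\dd\hnu$ does not depend on $t$. Differentiating at $t=0$, we obtain
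\begin{equation}\label{eq:div}
\int\partial_{y_i(x)}F(x)\dd\nu(x)=0 .
\end{equation}

\medskip
\noindent\emph{Step 3: Conditional measures on plaques.}
The set of points with discrete stabilizer is covered by countably many \emph{boxes} $O\Sigma$, see \cite{Kec} and \cite[Section 4]{BQ1}. Here $\Sigma\subseteq X$ is Borel, $O$ is an open neighborhood of $\Id$ in $G$, and the map $O\times\Sigma\to X$ is injective. We may take each $O$ relatively compact in a coordinate chart of $G$. We identify a box with $O\times\Sigma$, and we disintegrate the restriction of $\nu$ to it as $\int_\Sigma\varrho_z\otimes\delta_z\dd\vartheta(z)$.

Let $\phi\in C_c^\infty(O)$, and let $\psi$ be a bounded Borel function on $\Sigma$. The function $F(gz)=\phi(g)\psi(z)$, extended by $0$ outside the box, is smooth along the orbits with bounded derivatives. Apply \eqref{eq:div} to it, letting $\psi$ vary freely and $\phi$ vary in a countable $C^1$-dense family. We find that for $\vartheta$-almost every $z$, all $i$ and all $\phi\in C_c^\infty(O)$,
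\[
\int_O\partial_{y_i(gz)}\phi(g)\dd\varrho_z(g)=0 .
\]
View $y_i(gz)$ as a tangent vector at $g$, by right translation. Then this identity says that in the chart, the vector measure $y_i\varrho_z$ has zero divergence.

Let $d=\dim G$. For indices $i_1,\dots,i_d$, apply Theorem \ref{thm:DPR} to the matrix measure with rows $y_{i_1}\varrho_z,\dots,y_{i_d}\varrho_z$. It shows that the singular part of $\varrho_z$ gives no mass to the set where $y_{i_1},\dots,y_{i_d}$ form a basis. By Step 2, these countably many sets cover almost all of $O$. Hence $\varrho_z$ is absolutely continuous for almost every $z$.

\medskip
\noindent\emph{Step 4: Conclusion.}
We can now write $\nu$ as a countable sum of measures of the form $F(g,z)\dd g\dd\vartheta(z)$, each living in one box. Here $F$ is integrable and vanishes when $g$ is outside a compact subset of $O$. Left translation is continuous in $L^1$, so each summand satisfies \eqref{eq:TV}. The same holds for $\nu$ by dominated convergence.
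\end{proof}

\section{Proof of the main statements}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The Lie algebra of the stabilizer of $x$ in $G$ is an equivariant Borel function of $x$. By Lemma \ref{lm:field}, it equals $\kg$ almost everywhere or $\{0\}$ almost everywhere. In the first case, $\nu$ is carried by the $G$-fixed points, so almost every $\nu_b$ is $G$-discrete.

In the second case, we are in the setting of \S\ref{ss:leaf}. If $s=\delta_0$ almost everywhere, we apply Proposition \ref{pr:discrete}. Otherwise, Propositions \ref{pr:transl} and \ref{pr:ac} give \eqref{eq:TV}. For almost every $b$ and every $u\in U_{\xi(b)}$, we have $w_n^{-1}uw_n\to\Id$ by Lemma \ref{lm:backward}. Therefore
\[
\norm{uw_n\nu-w_n\nu}_{\mathrm{TV}}=\norm{(w_n^{-1}uw_n)\nu-\nu}_{\mathrm{TV}}\to0 .
\]
Since $w_n\nu$ converges weakly to $\nu_b$, we get $u\nu_b=\nu_b$.
\end{proof}

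\begin{proof}[Proof of Theorem \ref{thm:inv}]
Let $\nu$ be an ergodic $\Gamma$-invariant probability measure, and let $\mu$ be uniform on a finite symmetric generating set of $\Gamma$. Then $\nu$ is an ergodic $\mu$-stationary measure and $\nu_b=\nu$. There is no projective factor, because a Zariski-dense subgroup preserves no probability measure on $G/Q$.

If $\nu$ is not $G$-discrete, Theorem \ref{thm:smooth} shows that its stabilizer in $G$ contains some $U_\xi$. This stabilizer is closed and normalized by $\Gamma$. Its Lie algebra is thus a non-zero ideal of $\kg$, and so the stabilizer is $G$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Here $H=G$. We start with a statement which is valid in every rank.

\begin{proposition}[Reduction to a $P$-invariant measure]\label{pr:poisson}
Assume that $H=G$ and that $\nu_b$ is $U_{\xi(b)}$-invariant for almost every $b$. Then there is a $P$-invariant probability measure $\lambda$ on $X$ such that for almost every $b$,
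\begin{equation}\label{eq:lambda}
\int_M m\,\kappa(\xi(b))^{-1}\nu_b\dd m=\lambda .
\end{equation}
\end{proposition}

For instance, if $G=\mathrm{PSL}_2(\R)$, then $M$ is trivial and $\nu=\int\kappa(\xi)\lambda\dd\nu_\cF(\xi)$.

\begin{proof}
Let $\cY$ be the compact space of $U$-invariant probability measures on $X$. The map $\Phi(b)=\kappa(\xi(b))^{-1}\nu_b$ takes values in $\cY$, and it is equivariant for the cocycle $\ell$. We apply Lemma \ref{lm:pasts} to it, with the one-point space in place of $X$. The two pasts are then independent. We obtain that $D(\xi,\xi')$ is almost surely constant modulo $\ka_0$, for $\nu_\cF\otimes\nu_\cF$-almost every $(\xi,\xi')$. Let us deduce that $\ka_0=\ka$.

By \eqref{eq:D} and \ref{P2}, the law of $D(\xi,\xi')$ depends continuously on $(\xi,\xi')\in\cF^2$. Its image in $\ka/\ka_0$ is therefore a Dirac mass for all $\xi,\xi'$ in $\cF_0=\supp\nu_\cF$. As $D(\xi,\xi')+D(\xi',\xi'')=D(\xi,\xi'')$, there is a continuous map $\psi:\cF_0\to\ka/\ka_0$ such that
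\[
D(\xi,\xi')\equiv\psi(\xi)-\psi(\xi')\pmod{\ka_0}\quad\text{almost surely.}
\]
The same holds for $D^+$. By \eqref{eq:Dplus} and continuity, for every $g\in\supp\mu$, the element
\[
\chi(g)=\sigma(g,\xi)+\psi(g\xi)-\psi(\xi)\in\ka/\ka_0
\]
does not depend on $\xi\in\cF_0$. By the cocycle relation, this remains true on the semigroup $\Gamma^+$ generated by $\supp\mu$, and $\chi:\Gamma^+\to\ka/\ka_0$ is a homomorphism.

Let $g\in\Gamma^+$ be loxodromic. The set $\cF_0$ is closed, $g$-stable and Zariski-dense, so it contains the attracting flag of $g$. Evaluating at this flag gives $\chi(g)\equiv j(g)$. Hence $j(gg')-j(g)-j(g')\in\ka_0$ whenever $g,g',gg'\in\Gamma^+$ are loxodromic. By \ref{P4}, we get $\ka_0=\ka$.

Thus for almost every $b$, the $MA$-orbit of $\Phi(b)$ equals its $M$-orbit. The left-hand side of \eqref{eq:lambda} is therefore invariant under $A$, as well as under $M$ and $U$. By equivariance of $\Phi$, it is then a $T$-invariant function of $b$, hence it is constant.
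\end{proof}

We use the Nevo--Zimmer theorem \cite[Theorem 1]{NZ02} in the following form. Suppose that $G$ has real rank at least $2$. Let $\lambda$ be a $P$-invariant probability measure such that $\bar\lambda=\int_Kk\lambda\dd k$ is $G$-ergodic. Then either $\lambda=\bar\lambda$ is $G$-invariant, or there is a $G$-equivariant measurable map from $(X,\bar\lambda)$ to some $G/Q$ with $Q\neq G$ parabolic.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that the first two alternatives fail. By Theorem \ref{thm:smooth} and Proposition \ref{pr:poisson}, there is a $P$-invariant measure $\lambda$ satisfying \eqref{eq:lambda}. For every $G$-invariant Borel set $X'\subseteq X$, that identity gives $\nu_b(X')=\lambda(X')$ almost surely. Hence
\begin{equation}\label{eq:same}
\bar\lambda(X')=\lambda(X')=\nu(X')\in\{0,1\}.
\end{equation}
In particular $\bar\lambda$ is $G$-ergodic.

Suppose there is a $G$-equivariant map $(X,\bar\lambda)\to G/Q$. After a modification on a null set, it is strictly equivariant on a $G$-invariant Borel set $X'$ with $\bar\lambda(X')=1$, see \cite[Proposition B.5]{Zim}. By \eqref{eq:same}, we have $\nu(X')=1$. So $\nu$ has a projective factor, which was excluded.

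Therefore $\lambda$ is $G$-invariant and $G$-ergodic. By Moore's theorem \cite[Theorem 2.2.15]{Zim}, it is $U$-ergodic, hence extremal among $U$-invariant probability measures. The measures averaged in \eqref{eq:lambda} are $U$-invariant, so almost all of them equal $\lambda$. Since $\lambda$ is $G$-invariant, this gives $\nu_b=\lambda$ for almost every $b$, and $\nu=\lambda$.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:join}]
Take for $C$ the group $\Gamma$ with the discrete topology. Let $H=G\times C$ act on $Y\times G/\Lambda$ by $(g,\gamma)(y,x)=(\gamma y,gx)$, and apply Theorem \ref{thm:inv} to the diagonal copy of $\Gamma$ in $H$. The $G$-orbits are the fibers over $Y$.

If $\nu$ is $G$-invariant, so is almost every fiber measure, and we are in the first case. If $\nu$ is $G$-discrete, almost every fiber measure is atomic. The atoms of maximal mass in their fiber form a $\Gamma$-invariant set of positive measure, which is conull by ergodicity. So almost every fiber measure is uniform on a finite set. The cardinality of this set is constant by ergodicity of $\eta$.
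\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:irs}]
If the measure is not $G$-discrete, it is $G$-invariant by Theorem \ref{thm:inv}, and it is then $G$-ergodic. By the Stuck--Zimmer theorem \cite{SZ}, in the form given in \cite{ABB}, it is the Dirac mass at $G$ or at $\{\Id\}$, or the law of a Haar-random conjugate of a lattice. The two Dirac masses are $G$-discrete.
\end{proof}

\end{document}
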